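# Strong Macdonald theorems beyond the adjoint representation, and the failure of higher Chevalley restriction

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a regularity principle that reduces the cohomology of certain current algebras to its lowest weights. It gives a strong Macdonald theorem for every representation satisfying one numerical inequality; the theorem of Fishel, Grojnowski and Teleman is the adjoint case. It determines $H^*(\mathfrak g[x,y],\mathfrak g)$ in all $x$-degrees and all $y$-degrees up to the dual Coxeter number. It also shows that the Drinfeld homomorphism of every simply connected space is an isomorphism up to the rank. We deduce that the Chen–Ngô conjecture on commuting schemes is false for every simple Lie algebra outside types A and C.

## 1. Results

Let $\mathfrak g$ be a complex semisimple Lie algebra with Cartan subalgebra $\mathfrak t$, Weyl group $W$, simply connected group $G$ and compact form $K$. When $\mathfrak g$ is simple, $r$ is its rank, $\theta$ its highest root, $(\theta,\theta)=2$, and $h$ its **dual** Coxeter number. Cochains of graded Lie algebras are graded duals of chains.

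Berest, Ramadoss and Yeung [BRY] proved that $\mathrm{HR}_*(X,G)^G\cong H^{-*}(\mathfrak g\otimes\mathcal A_X,\mathfrak g)$, where $\mathcal A_X$ is a Sullivan model of $X$. They asked when this algebra is free, and when their Drinfeld homomorphism into it is an isomorphism. Their positive answer covers models with at most one even and one odd generator. It rests on the strong Macdonald theorem [FGT], for which they asked for a simpler proof.

### Other representations

For a finite-dimensional $G$-module $V$ and $\mu$ in the coroot lattice, put
$$b_V(\mu)=\sum_{\gamma(\mu)>0}\binom{\gamma(\mu)}2,$$
summed over the weights $\gamma$ of $V$ with multiplicity. Call $V$ *dominated* if $b_V(\mu)\le b_{\mathfrak g}(\mu)$ for all $\mu$, and *strictly dominated* if the inequality is strict for $\mu\ne0$. Write $JZ$ for the arc scheme of $Z$, and $v(x)$ for the universal arc in $V$.

**Theorem A.** Let $\mathcal H^*=H^*(\mathfrak g[x],\mathfrak g;\mathcal O(JV))$.

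1. If $V$ is strictly dominated, then $\mathcal H^{>0}=0$ and $\mathcal H^0=\mathcal O(J(V/\!/G))$. If the Hilbert series of $\mathcal O(V)^G$ is written as $\prod_n(1-t^n)^{-a_n}$, then
$$\int_K\prod_{j\ge0}\frac{\det(1-q^{j+1}k\mid\mathfrak g)}{\det(1-tq^jk\mid V^*)}\,dk=\prod_{n\ge1}\prod_{j\ge0}(1-t^nq^j)^{-a_n}.\tag{1}$$
The same holds with a separate parameter $t_i$ for each summand of $V$.
2. Let $V$ be dominated, with $\mathcal O(V)^G$ a polynomial ring on homogeneous elements $P_i$. Suppose that contraction with the action, $\Omega^1(V)^G\to(\mathfrak g^*\otimes\mathcal O(V))^G$, has kernel free on the $dP_i$ and cokernel free on homogeneous elements $\Theta_j$. Then $\mathcal H^*$ is the free graded-commutative algebra on the Taylor coefficients of the functions $P_i(v(x))$ and of the 1-cocycles $\xi\mapsto\langle\Theta_j(v(x)),\xi'(x)\rangle$.

The case $V=\mathfrak g$ of part 2 is [FGT, Theorem B], proved there by Hodge theory. Slofstra [Sl] extended it to twisted and parahoric algebras. The degree zero question was studied in [LSS]. Formula (1) includes integrals of Askey–Wilson and Gustafson [Gu], and an $E_7$ integral for which Okazaki and Smith [OS] conjectured a product formula (see §5).

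### Two even variables

The algebra $H^*(\mathfrak g[x,y],\mathfrak g)$ is the invariant representation homology of $\mathbb{CP}^\infty\times\mathbb{CP}^\infty$, which [BRY] does not cover. Define 2-cocycles $S_{ab}$ of bidegree $(a,b)$ by
$$(\xi,\eta)\,df\wedge dg=\sum_{a,b\ge1}S_{ab}(\xi f,\eta g)\,x^{a-1}y^{b-1}dx\wedge dy .$$

**Theorem B.** Let $\mathfrak g$ be simple. The Drinfeld homomorphism
$$\mathbb C[S_{ab}:a,b\ge1]\longrightarrow H^*(\mathfrak g[x,y],\mathfrak g)$$
is an isomorphism in every bidegree $(a,b)$ with $\min(a,b)<h$. In bidegree $(a,h)$ with $a\ge h$ it is surjective, and its kernel is spanned by the coefficient of $z^a$ in $(\sum_iS_{i1}z^i)^h$.

Taking Euler characteristics gives
$$\int_K\prod_{\substack{a,b\ge0\\a+b>0}}\det(1-q^at^bk\mid\mathfrak g)\,dk\equiv\prod_{a,b\ge1}\frac1{1-q^at^b}-\frac{q^ht^h}{1-q}\pmod{t^{h+1}}.$$

The best previous result for all types concerns the *diagonal* part, where the cohomological degree equals $a+b$. Cachazo, Douglas, Seiberg and Witten conjectured that it is $\mathbb C[S]/(S^h)$, where $S=S_{11}$. Kumar [Ku] proved uniformly that $S$ generates it. The nilpotency order was found case by case [CDSW, Wi, EK, E, CF]. Theorem B contains that conjecture, and its proof is uniform.

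### Commuting schemes

Let $\mathcal C^d(\mathfrak g)\subset\mathfrak g^d$ be the scheme defined by $[x_i,x_j]=0$. Chen and Ngô [CN1] conjectured that
$$\mathrm{res}_d:\mathcal O(\mathcal C^d(\mathfrak g))^G\to\mathcal O(\mathfrak t^d)^W$$
is always an isomorphism. This holds in types A [Va] and C [CN2], and for $d=2$ [LNY, SY].

**Theorem C.** Let $\mathfrak g$ be simple. The Gram determinant $\Delta_d=\det((x_i,x_j))_{i,j\le d}$ is nonzero in $\mathcal O(\mathcal C^d(\mathfrak g))$ if and only if $d<h$. The map $\mathrm{res}_d$ is not injective, and $\mathcal C^d(\mathfrak g)/\!/G$ is not reduced, in these cases:

- $d\ge3$ in type $G_2$;
- $d\ge4$ in types $B_r$ ($r\ge3$) and $F_4$;
- $d\ge5$ in types $D_r$ ($r\ge4$), $E_6$, $E_7$, $E_8$.

Hence $\mathrm{res}_d$ is an isomorphism for all $d$ exactly in types A and C.

This contradicts the main characteristic zero statement of [SXX] for $\mathfrak{so}_n$, $n\ge7$. For that reason §7 includes an independent classical check for $\mathfrak{so}_7$. Failure of restriction for supercommuting variables is known [Ch], and Gram-determinant relations appear in related work [LLC]. I have not found Theorem C in the literature.

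### All spaces

**Theorem D.** Let $G$ be simple of rank $r$, and let $X$ be $\kappa$-connected ($\kappa\ge1$) of finite rational type. The Drinfeld homomorphism of $(X,G)$ is an isomorphism in degrees $\le\kappa(r+2)-2$, in particular in degrees $\le r$.

For classical groups, ranges of this kind come from Loday–Quillen–Tsygan stability [Lo]. Theorem D includes the exceptional groups.

### Method

We view each graded piece of the chain complex as a sheaf on $\mathrm{Sym}^n\mathbb A^1$. Factorization confines a minimal failure to the small diagonal. Khan [Kh] uses this reduction, together with depth and deformation arguments, for $\mathfrak{sl}_2[x,y]/(y^2)$. The new ingredient here is a bound, valid in all types, on the *weights* of local cohomology.

## 2. Three inequalities

Call the degree in $x$ the *weight*. We give formulas for simple $\mathfrak g$. For semisimple $\mathfrak g$, take products and add over the simple factors.

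Let $W^0$ be the set of affine Weyl group elements $w$ that are shortest in $wW$. The inversions $\{\beta>0:w\beta<0\}$ of such a $w$ have the form $j\delta-\alpha$ with $j\ge1$ and $\alpha>0$. Write their sum as
$$\hat\rho-w^{-1}\hat\rho=E(w)\delta-\lambda_w .$$
The $\lambda_w$ are distinct dominant weights, and
$$2hE(w)=(\lambda_w,\lambda_w+2\rho),\qquad\lambda_w+\rho\in W\rho+h\mu\tag{2}$$
for some $\mu$ in the coroot lattice. The Garland–Lepowsky theorem [GL] says that
$$H_*(x\mathfrak g[x])\cong\bigoplus_{w\in W^0}V(\lambda_w)^*,\tag{3}$$
with the summand for $w$ in weight $E(w)$. In particular $H_*(\mathfrak g[x],\mathfrak g)=\mathbb C$.

**Lemma 1.**

(a) With $\mu$ as in (2), $E(w)\le\lambda_w(\mu)-b_{\mathfrak g}(\mu)$.

(b) If $\mathfrak g$ is simple and $V(\lambda_w)\subset\mathfrak g^{\otimes k}$, then $E(w)-k\le k(k-1)/h$, with equality only if $\lambda_w=k\theta$.

(c) If moreover $k<r$, then $E(w)\le k$.

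*Proof.* (a) Expand $|\lambda_w+\rho-h\mu|^2=|\rho|^2$ and use $\sum_{\alpha>0}\alpha(\mu)^2=h(\mu,\mu)$. This gives
$$E(w)=\lambda_w(\mu)-\tfrac12\sum_{\alpha>0}\alpha(\mu)(\alpha(\mu)-1),$$
and the subtracted term is at least $b_{\mathfrak g}(\mu)$.

(b) We have $\lambda_w\le k\theta$, and the Casimir eigenvalue is strictly increasing in the dominance order on dominant weights. Its value at $k\theta$ is $2k(k+h-1)$. Apply (2).

(c) Assume $w\ne1$. Let $u$ be the longest terminal segment of a reduced word for $w$ that omits some generator $s_i$. The word ends in $s_0$, so $i\neq0$. The inversions of $u$ are inversions of $w$ and do not involve $\alpha_i$. With $\omega$ the $i$-th fundamental coweight,
$$E(u)\theta(\omega)=\lambda_u(\omega)\le\lambda_w(\omega)\le k\theta(\omega).$$
If $u\ne w$, then $u$ involves $r$ generators, so $r\le\ell(u)\le E(u)\le k$, a contradiction. ∎

## 3. Separation of points

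The next lemma is the level zero case of Teleman's factorization [Te]. We need it for a specific map, so we prove it, using Demazure's argument for the Borel–Weil–Bott theorem. Write $C(L)=C_*(\mathfrak g[x],\mathfrak g;L)$.

**Lemma 2.** Let $L,N$ be finite-dimensional $\mathfrak g[x]$-modules. Suppose $L$ is killed by $(x-z)^e\mathfrak g[x]$ and $N$ by $f\mathfrak g[x]$, where $f(z)\ne0$. Then the coproduct $C(L\otimes N)\to C(L)\otimes C(N)$ is a quasi-isomorphism.

*Proof.* Put $t=x-z$, $I=\mathfrak b\oplus t\mathfrak g[t]$ and $C^I(L)=C_*(I,\mathfrak t;L)$, where $\mathfrak b$ is the Borel subalgebra. For a locally finite $\mathfrak g$-module $T$, Kostant's theorem gives $H_*(\mathfrak b,\mathfrak t;T)=T_{\mathfrak g}$. Applying this to the terms of $C_*(t\mathfrak g[t];-)$ shows that $C^I\to C$ is a quasi-isomorphism on finite-dimensional $\mathfrak g[x]$-modules.

Call a finite-dimensional $\mathfrak t$-semisimple $I$-module $L$ *good* if $C^I(L\otimes N)\to C^I(L)\otimes C^I(N)$ is a quasi-isomorphism. If two terms of a short exact sequence are good, so is the third. It therefore suffices to treat the integral characters $\mathbb C_\nu$. The trivial character is good, because $C^I(\mathbb C)\simeq\mathbb C$.

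Let $e_i\in I$ and $f_i\in\mathfrak g[t^{\pm1}]$ be the Chevalley generators for an affine simple root $\alpha_i$. We restrict roots to $\mathfrak t$, so $\alpha_0=-\theta$. Write $I=(\mathfrak t\oplus\mathbb Ce_i)\ltimes\mathfrak u_i$. The reductive algebra $\mathfrak l_i=\mathfrak t+\mathbb Ce_i+\mathbb Cf_i$ acts locally finitely on $\mathfrak u_i$. It also acts compatibly on $N$, since $t$ is invertible modulo $f$.

Let $T$ be a finite-dimensional simple $\mathfrak l_i$-module. The coroot $\alpha_i^\vee$ has eigenvalue $\le0$ on $H_0(\mathbb Ce_i;T)$ and $\ge2$ on $H_1(\mathbb Ce_i;T)$. Thus
$$H_*(\mathfrak t\oplus\mathbb Ce_i,\mathfrak t;\mathbb C_\lambda\otimes T)=0\quad\text{if }\lambda(\alpha_i^\vee)=-1.$$
Let $\mathfrak u_i$ act trivially on $T$, and apply this vanishing to the simple summands of $C_*(\mathfrak u_i;T)$ and $C_*(\mathfrak u_i;T\otimes N)$. Both $C^I(\mathbb C_\lambda\otimes T)$ and $C^I(\mathbb C_\lambda\otimes T\otimes N)$ are acyclic, so $\mathbb C_\lambda\otimes T$ is good.

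If $m=\nu(\alpha_i^\vee)+1\ge0$, there is such a module with weights $\nu,\nu-\alpha_i,\dots,\nu-m\alpha_i=s_i\cdot\nu$. For $m=0$, this shows that $\mathbb C_\nu$ is good. For $m\ge1$, removing the two ends leaves zero or another such module. Hence $\mathbb C_\nu$ is good if and only if $\mathbb C_{s_i\cdot\nu}$ is good.

These reflections move any $\nu$ into the alcove where $\nu(\alpha_i^\vee)\ge-1$ for all $i$. There, either some value is $-1$ or $\nu=0$. ∎

## 4. The regularity principle

Our complexes carry a *level* and a *weight* besides the homological degree. A subscript $n$ denotes the level. They also carry commuting chain operators $p_1,p_2,\dots$, where $p_j$ preserves level and raises weight by $j$. These act on tensor products by the Leibniz rule.

A *line* of level $n\ge1$ and weight $e\ge0$ is a space $\mathbb C[x]u$, placed in one degree and in level $n$, where $x^ju$ has weight $e+j$ and $p_j$ acts as $nx^j$. Below, $\mathrm{Sym}$ is the graded symmetric coalgebra. We compare two dg coalgebras.

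- **The source.** Let $Y=\bigoplus_{n\ge1}Y_n$ be a graded $\mathfrak g$-module of weight zero, with each $Y_n$ finite-dimensional. Then $Y[x]$ is a sum of lines. Give $M=\mathrm{Sym}(Y[x])$ a $\mathfrak g[x]$-equivariant coalgebra differential, and put $C=C_*(\mathfrak g[x],\mathfrak g;M)$.
- **The target.** Let $F=\mathrm{Sym}(U)$, with a coalgebra differential, where $U=\bigoplus_{n\ge1}U_n$ and each $U_n$ has a finite $p$-stable filtration whose quotients are lines.

With $\Pi$ denoting parity reversal, define
$$N=\mathrm{Sym}\big(\Pi Y\otimes x^{-1}\mathbb C[x^{-1}]\big),\qquad\Gamma_n=\bigoplus_{w\in W^0}\mathrm{Hom}_{\mathfrak g}(V(\lambda_w),N_n).$$
A copy of $V(\lambda_w)$ of weight $-m$ in $N_n$ contributes to $\Gamma_n$ in weight $E(w)-m$.

**Theorem 3.** Let $\varphi:C\to F$ be a map of dg coalgebras preserving the gradings and the $p_j$. Fix $n\ge1$ and an integer $c\ge0$. Assume:

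(i) $\varphi$ is a quasi-isomorphism in all levels $<n$;

(ii) $\varphi_n$ is a quasi-isomorphism in weights $\le c$;

(iii) the lines of $F$ have weight $\le\min(c,1)$;

(iv) $\Gamma_n$ vanishes in weights $>c$.

Then $Q=H_*(\mathrm{cone}\,\varphi_n)$ is a free $\mathbb C[p_1]$-module generated in weight $c+1$. Its rank is at most the dimension of the weight $c$ part of $\Gamma_n$. In particular, $\varphi_n$ is a quasi-isomorphism if $\Gamma_n$ lies in weights $<c$.

*Proof.* Put $R=\mathbb C[p_1,\dots,p_n]$. An effective divisor $\sum n_i[z_i]$ on $\mathbb A^1$ defines the point $p_j=\sum n_iz_i^j$ of $\operatorname{Spec}R$. Every closed point comes from exactly one divisor of degree $n$.

*Step 1: finiteness.* A tensor product of lines of levels $n_1,\dots,n_k$ is $\mathbb C[x_1,\dots,x_k]$, with $p_j=\sum n_ix_i^j$. If $\sum n_i\le n$, it is finite over $R$, because the coefficients of $\prod(T-x_i)^{n_i}$ come from $R$. So $M$ and $F$ are bounded complexes of finite $R$-modules in levels $\le n$.

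Let $L$ be a term of one of these levels of $M$, and filter $C(L)$ by the weight of $L$. The filtration is finite in each total weight. By (3), the first page is $\bigoplus_w\mathrm{Hom}_{\mathfrak g}(V(\lambda_w),L)$. This is finite over $R$, since $L$ has finitely many $\mathfrak g$-types. The $p_j$ act on all pages. Hence $H_*(C_m)$ is finite over $R$ for $m\le n$, and so is $Q$. The same argument applies over $R\otimes R$ to a tensor product of two such terms.

*Step 2: $Q$ is supported on the divisors $n[z]$.* Any other divisor of degree $n$ is $D=D'+D''$, with $D'=n'[z]$, $z\notin\operatorname{supp}D''$, and degrees $n',n''>0$. Let $\widehat R$ be the completion of $R$ at $D$, and $\widehat R_2$ the completion of $R\otimes R$ at $(D',D'')$. We claim that for $Z=C$ and $Z=F$ the coproduct induces a quasi-isomorphism
$$Z_n\otimes_R\widehat R\longrightarrow(Z_{n'}\otimes Z_{n''})\otimes_{R\otimes R}\widehat R_2.\tag{4}$$
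Given the claim, (i) and flatness of completion imply $Q\otimes_R\widehat R=0$.

First let $Z$ be the symmetric coalgebra on a direct sum of lines. The completion of a tensor product of lines is the sum of the rings $\mathbb C[[x_1-z_1,\dots,x_k-z_k]]$ over the tuples with $\sum n_i[z_i]=D$. Each tuple splits uniquely into the entries equal to $z$ and the rest. Taking symmetric group invariants shows that (4) is an isomorphism. This covers $M$. It also covers $F$, by passing to the associated graded of the filtration on $U$.

For $Z=C$, it remains to show that
$$C(M_{n'}\otimes M_{n''})\to C(M_{n'})\otimes C(M_{n''})$$
is a quasi-isomorphism at $(D',D'')$. By Step 1 and Nakayama's lemma, we may check this after tensoring with the Koszul complex of that point. We may also replace $M_{n'}$ and $M_{n''}$ by single terms. The Koszul homology of such a term is finite-dimensional. It is killed by $f^e\mathfrak g[x]$ for large $e$, where $f$ is the equation of $D'$ or $D''$ respectively, because each $f(x_i)$ acts nilpotently. Lemma 2 applies to these homology modules, and the claim follows by long exact sequences.

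*Step 3: local cohomology.* Let $\mathfrak m=(p_1,\dots,p_n)$. The local cohomology at $\mathfrak m$ of $\mathbb C[x_1,\dots,x_k]$ lies in degree $k$ and equals
$$(x_1\cdots x_k)^{-1}\mathbb C[x_1^{-1},\dots,x_k^{-1}].$$
Permutations act on it with an extra sign. By (iii), the homology of $R\Gamma_{\mathfrak m}F_n$ therefore lies in weights $<c$. The same formula shows that the total local cohomology of the terms of $M_n$ is $N_n$, as a weight-graded $\mathfrak g$-module.

Using the Čech complex, $R\Gamma_{\mathfrak m}C_n=C(R\Gamma_{\mathfrak m}M_n)$. The weights of $N_n$ are bounded above. So the filtration of each local cohomology module by its parts of weight $\ge b$ starts at zero and is exhaustive as $b\to-\infty$. The ideal $x\mathfrak g[x]$ acts trivially on the successive quotients. By (3), in every weight,
$$\dim H_*(R\Gamma_{\mathfrak m}C_n)\le\dim\Gamma_n .$$

*Step 4: conclusion.* The curve of divisors $n[z]$ has coordinate $p_1$. By Steps 1 and 2, $Q$ is finite over $\mathbb C[p_1]$, and $H^i_{\mathfrak m}Q=H^i_{(p_1)}Q$ vanishes for $i>1$. The spectral sequence for $R\Gamma_{\mathfrak m}(\mathrm{cone}\,\varphi_n)$ thus has two adjacent columns and degenerates. In every weight $\ge c$ we obtain
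$$\dim H^0_{(p_1)}Q+\dim H^1_{(p_1)}Q\le\dim\Gamma_n.\tag{5}$$
By (iv), the torsion of $Q$ lies in weights $\le c$, so it vanishes by (ii). Hence $Q$ is free. A generator of weight $a$ contributes to $H^1_{(p_1)}Q$ in weight $a-1$. So (ii) and (iv) force $a=c+1$, and (5) in weight $c$ bounds the rank. ∎

In level zero, $C_0\simeq\mathbb C=F_0$ by (3). This starts every induction below.

## 5. Proof of Theorem A

Take $Y=V$ in level one and degree zero, with zero differential on $M$. The graded dual $C^\vee$ computes $\mathcal H^*$. The transpose of $p_j$ is the derivation $v(x)\mapsto x^jv(x)$. Here $N_n=\Lambda^n(V\otimes x^{-1}\mathbb C[x^{-1}])$.

Suppose $V(\lambda_w)$ occurs in $N_n$ in weight $-m$. Choose a weight basis $v_\gamma$ of $V$. Some wedge of *distinct* vectors $v_\gamma x^{-j}$ then has $\sum\gamma=\lambda_w$ and $\sum j=m$. By Lemma 1(a),
$$E(w)-m\le\sum(\gamma(\mu)-j)-b_{\mathfrak g}(\mu)\le b_V(\mu)-b_{\mathfrak g}(\mu).\tag{6}$$
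The last step holds because $b_V(\mu)$ is the sum of all positive numbers $\gamma(\mu)-j$ with $j\ge1$. If $\mu=0$, the middle expression is $-m$. Thus for $n\ge1$, the space $\Gamma_n$ lies in weights $\le0$ if $V$ is dominated, and in weights $<0$ if $V$ is strictly dominated.

**Part 1.** Let $B\to\mathcal O(V)^G$ be the minimal free graded-commutative dg resolution. Its generators $u$ have cohomological degree $\le0$ and positive polynomial degree $n_u$, which we take as the level. There are finitely many in each level.

Let $JB$ be free on the coefficients of series $u(x)=\sum_j u_jx^j$, with $d(u(x))=(du)(x)$. There is a dg algebra map $JB\to C^\vee$ sending $u(x)$ to $f_u(v(x))$, where $f_u$ is the image of $u$ in $\mathcal O(V)^G$. It intertwines $u(x)\mapsto n_ux^ju(x)$ with the transpose of $p_j$.

Its dual is a map $\varphi:C\to F$ with all lines of weight zero. In weight zero it is dual to $B\to\mathcal O(V)^G$. Theorem 3 with $c=0$, and induction on $n$, show that $\varphi$ is a quasi-isomorphism.

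Now $JB$ lies in degrees $\le0$ and $C^\vee$ in degrees $\ge0$. So both have cohomology only in degree zero, equal to $H^0(JB)=\mathcal O(J(V/\!/G))$. Comparing Euler characteristics gives (1). A multigraded choice of $B$ gives the version with several parameters.

**Part 2.** The stated 1-cochains are relative cocycles, by equivariance of $\Theta_j$ and the identity $[\xi,\eta]'=[\xi',\eta]+[\xi,\eta']$. Map the free algebra on the stated generators to $C^\vee$, and dualize. Each $P_i$ gives a line of weight zero, and each $\Theta_j$ a line of weight one.

In weight zero, $C^\vee$ is $\mathcal O(V)^G$. In weight one, it is the two-term complex $\Omega^1(V)^G\to(\mathfrak g^*\otimes\mathcal O(V))^G$. The hypotheses say exactly that our map is a quasi-isomorphism in these two weights. Apply Theorem 3 with $c=1$. ∎

**The adjoint case.** By Chevalley and Kostant [Ko], $\mathcal O(\mathfrak g)^G$ is polynomial and $(\mathfrak g^*\otimes\mathcal O(\mathfrak g))^G$ is free on the $dP_i$. So the contraction map is zero, and part 2 with $\Theta_i=dP_i$ is the strong Macdonald theorem.

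**Strictly dominated examples.** If $V$ is self-dual and has the same trace form as $\mathfrak g$, then for dominant $\mu$,
$$2\big(b_{\mathfrak g}(\mu)-b_V(\mu)\big)=\sum_{\gamma(\mu)>0}\gamma(\mu)-2\rho(\mu).$$
This is positive for $\mu\neq0$ in the following cases.

| $G$ | $V$ | Lower bound |
|---|---|---|
| $SL_n$ | $(\mathbb C^n\oplus\mathbb C^{n*})^{\oplus n}$ | $\sum\lvert\mu_i\rvert$ |
| $Sp_{2n}$ | $(\mathbb C^{2n})^{\oplus(2n+2)}$ | $2\sum\mu_i$ |
| $Sp_{2n}$ | $\Lambda^2\mathbb C^{2n}\oplus(\mathbb C^{2n})^{\oplus4}$ | $2\sum\mu_i$ |
| $E_7$ | $\mathbf{56}^{\oplus3}$ | $2\sum\alpha_i(\mu)$ |

In the last row, the weights of positive height sum to $6(\omega_2+\omega_5+\omega_7)$, in Bourbaki's numbering. Subtracting $2\rho$ leaves the simple root coefficients $(2,8,6,12,12,8,6)$.

## 6. Proofs of Theorems B and D

Let $\mathfrak g$ be simple, with basic invariants $P_i$ of degrees $d_i\ge2$. For a free graded-commutative algebra $A=\mathrm{Sym}(T)$, the formula
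$$\xi_1a_1\wedge\dots\wedge\xi_{d_i}a_{d_i}\longmapsto P_i(\xi_1,\dots,\xi_{d_i})\,da_1\wedge\dots\wedge da_{d_i},$$
with Koszul signs, defines a chain map to closed forms. These maps assemble to a natural dg coalgebra map
$$\varphi:C_*(\mathfrak g\otimes A,\mathfrak g)\to\mathrm{Sym}\Big(\bigoplus_i\Omega^{d_i}_{\rm cl}(A)[d_i]\Big).\tag{7}$$
For a minimal Sullivan model, its dual is the Drinfeld homomorphism. This is [BRY, Lemma 4.1 and Theorem 4.3], after identifying $\Omega^{d-1}/d\Omega^{d-2}$ with $\Omega^d_{\rm cl}$.

Suppose $T=\mathbb Cx\oplus T'$ is finite-dimensional and in degree zero. Put $A'=\mathrm{Sym}(T')$, and let the level be the degree in $T'$. Let $p_j$ act through $x^j$ times the Euler derivation of $A'$.

The source of (7) has the form required in §4, with $Y=\mathfrak g\otimes A'_{>0}$ in degree one. In positive level, the Poincaré lemma exhibits $\Omega^d_{\rm cl}(A)$ as an extension of $\mathbb C[x]\otimes\Omega^d_{\rm cl}(A')$ by $\mathbb C[x]\,dx\otimes\Omega^{d-1}_{\rm cl}(A')$. So the target has lines of weights zero and one.

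A term of $N_n$ has $k\le n$ adjoint factors and weight at most $-k$. Lemma 1 therefore gives:
$$\Gamma_n\text{ lies in weights}\le n(n-1)/h,\quad\text{and in weights}\le0\text{ if }n<r.\tag{8}$$

### Theorem B below level $h$

Take $A=\mathbb C[x,y]$. Only the quadratic invariant contributes to (7), and the dual of (7) is the map in Theorem B.

In level one, both complexes vanish in weight zero. In weight one, the map is the isomorphism $(\mathfrak gx\otimes\mathfrak gy)_{\mathfrak g}\to\mathbb C\,dx\wedge dy$. Theorem 3 with $c=1$ settles level one.

Let $2\le n\le h$, and assume the result in levels below $n$. Exchanging $x$ and $y$ shows that $\varphi_n$ is a quasi-isomorphism in weights $\le n-1$. Apply Theorem 3 with $c=n-1$. If $n<h$, then (8) puts $\Gamma_n$ in weights $<c$, so $\varphi_n$ is a quasi-isomorphism. This proves the first assertion. In particular $S^{h-1}\ne0$.

### Theorem B in level $h$

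By Lemma 1(b), the weight $h-1$ part of $\Gamma_h$ can come only from $V(h\theta)\subset\mathrm{Sym}^h(\mathfrak g\,yx^{-1})$. So it has dimension at most one. By Theorem 3, in each bidegree $(a,h)$ the dimensions of the kernel and cokernel sum to at most one.

It remains to prove $S^h=0$. Repeated application of the derivation dual to $\partial/\partial x$ then puts the stated nonzero polynomials in the kernel. The relation $S^h=0$ is known case by case. Here is a uniform proof.

Let $\mathrm{Gr}\simeq\Omega K$ be the affine Grassmannian, with Schubert varieties $X_w$ and dual classes $\varepsilon^w$, for $w\in W^0$. Its cohomology is polynomial on the loop suspensions $y_1,\dots,y_r$ of the generators of $H^*(K)$. These classes are primitive, and only $y_1$ has degree two.

Kumar [Ku, Theorem 2.2 and the proofs of Lemma 2.3 and Theorem 2.8] constructs an algebra map $\Phi$ from $H^*(\mathrm{Gr})$ to the diagonal cohomology with these properties:

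- $\Phi(y_1)$ is a nonzero multiple of $S$, and $\Phi(y_i)=0$ for $i>1$;
- $\Phi(\varepsilon^w)=0$ whenever $E(w)>\ell(w)$.

Let $\zeta=[X_{s_0}]$. Its Pontryagin products are given by the formula [LS]
$$\zeta\cdot[X_w]=\sum_{i\,:\ w<s_iw\in W^0}a_i^\vee[X_{s_iw}],$$
where the $a_i^\vee>0$ are the affine comarks. (The image of $\zeta$ in the affine flag variety is $\sum a_i^\vee[\mathbb P^1_i]$, and convolution with $\mathbb P^1_i$ sends $[X_w]$ to $[X_{s_iw}]$ or zero.)

Hence $\langle\varepsilon^w,\zeta^h\rangle>0$ for every $w\in W^0$ of length $h$. By primitivity, $\zeta^h$ annihilates the ideal $(y_2,\dots,y_r)$. So $y_1^h$ has nonzero coefficient in $\varepsilon^w$, and $\Phi(\varepsilon^w)$ is a nonzero scalar times $S^h$.

We need one such $w$ with $E(w)>h$. One of the translations by $\pm\theta^\vee$ has inversion set
$$\{\delta-\theta,\ 2\delta-\theta\}\cup\{\delta-\alpha:\alpha(\theta^\vee)=1\}.$$
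The last set consists of $h-2$ pairs, each with sum $2\delta-\theta$. Order the inversions by the terminal segments of a reduced word. The root $\delta-\theta$ comes first. By convexity of this order, exactly one member of each pair precedes $2\delta-\theta$. So the terminal segment of length $h$ has $E=h+1$. Thus $S^h=0$. ∎

### Theorem D

The homology of the cone of (7) is a sum of Schur functors $\bigoplus_\nu Q_\nu\otimes\mathbb S_\nu(T)$. In characteristic zero the same multiplicity spaces apply to graded $T$.

If $T$ is an odd line, (7) is dual to Chevalley's isomorphism $\mathbb C[P_1,\dots,P_r]\cong\mathcal O(\mathfrak g)^G$. Hence $Q_\nu=0$ when $\nu$ is a single column.

We show by induction on $n<r$ that $Q_\nu=0$ whenever $|\nu|-\nu_1=n$. For $\dim T$ large, the lowest level in $\mathbb S_\nu(\mathbb Cx\oplus T')$ is $|\nu|-\nu_1$. So the case $n=0$ is level zero, and for $n\ge1$ the induction hypothesis gives condition (i).

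In level $n$ and weights $\le1$, only partitions of size at most $n+1$ occur. Each is a column or is covered by induction. This gives (ii) with $c=1$. Theorem 3 and (8) complete the induction. In particular, (7) is a quasi-isomorphism in polynomial degrees $\le r+1$.

Now let $(\mathrm{Sym}\,T,\partial)$ be the minimal model of $X$, so $T$ lies in degrees $\ge\kappa+1$. Filter both sides of (7) by polynomial degree, which $\partial$ strictly raises. Modulo polynomial degrees $\ge r+2$, the map is a quasi-isomorphism.

On either side, polynomial degree $D$ lies in cohomological degrees at least $(\kappa+1)D-D=\kappa D$. The discarded subcomplexes thus lie in degrees $\ge\kappa(r+2)$, and do not affect cohomology in degrees $\le\kappa(r+2)-2$. Dualizing proves the theorem. ∎

## 7. Proof of Theorem C

**Gram determinants.** The relative chains of $(\mathfrak g[x,y],\mathfrak g)$ of degree $2d$ and bidegree $(d,d)$ are the invariant tensors
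$$Z\in\Lambda^d\mathfrak g\otimes\Lambda^d\mathfrak g\subset\mathfrak g^{\otimes2d}.$$
The boundary has three independent components, involving $x^2$, $xy$ and $y^2$. By antisymmetry, $Z$ is a cycle exactly when applying the Lie bracket to any two of its $2d$ slots gives zero. Up to a nonzero constant, $S^d(Z)$ is the value on $Z$ of the multilinear function
$$D=\det\big((x_i,x_{d+j})\big)_{i,j\le d}.$$

The tensors killed by all these brackets are exactly the annihilator of the multilinear part of the ideal of $\mathcal C^{2d}(\mathfrak g)$. Averaging such a tensor over $K$, and antisymmetrizing in each group of $d$ slots, preserves both this condition and the value of $D$. Hence
$$S^d\ne0\iff D\ne0\text{ in }\mathcal O(\mathcal C^{2d}(\mathfrak g)).$$

The $d\times d$ minors of a generic symmetric $2d\times2d$ matrix span an irreducible $GL_{2d}$-module, of shape $(2^d)$. The commuting ideal is $GL_{2d}$-stable, so it contains $D$ if and only if it contains $\Delta_d$. Also, $\mathcal C^d$ is a retract of $\mathcal C^{2d}$. By Theorem B, $\Delta_d\ne0$ on $\mathcal C^d(\mathfrak g)$ exactly when $d<h$.

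Since $\Delta_{r+1}$ vanishes on $\mathfrak t^{r+1}$, the conjecture already fails whenever $h>r+1$, that is, outside types A and C.

**Reducing $d$.** Choose $z\in\mathfrak t$ whose centralizer $\mathfrak l$ has derived algebra $\mathfrak l'$ of type $G_2$, $B_3$ or $D_4$, according to the three cases of the theorem. Their dual Coxeter numbers are $4,5,6$. Put $d=\operatorname{rank}\mathfrak l'+1$, so that $\Delta_d\neq0$ on $\mathcal C^d(\mathfrak l')$. Consider
$$\iota:\mathcal C^d(\mathfrak l')\to\mathcal C^d(\mathfrak g),\qquad(x_i)\mapsto(z+x_1,x_2,\dots,x_d).$$
Let $\mathfrak m$ be the maximal ideal at $\iota(0)$ of $B=\mathcal O(\mathcal C^d(\mathfrak g))^G$.

Suppose $\mathrm{res}_d$ is injective. The invariants of the individual $x_i$ show that $\mathcal O(\mathfrak t^d)$ is finite over $B$, and that the points over $\mathfrak m$ form the orbit $W\iota(0)$. By Artin–Rees, there is $e>2d$ with this property: every $f\in B$ whose restriction to $\mathfrak t^d$ vanishes to order $e$ at $\iota(0)$ lies in $\mathfrak m^{2d+1}$.

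Choose a polynomial $\pi$ that equals $1$ to order $e$ at zero, and vanishes to order $e$ at each nonzero eigenvalue of $\operatorname{ad}z$. Put
$$f=\det\Big(\operatorname{Tr}_{\mathfrak g}\big(\pi(\operatorname{ad}x_1)\operatorname{ad}x_i\operatorname{ad}x_j\big)\Big)_{i,j\le d}\in B.$$
For $u\in\mathfrak l$, the operator $\pi(\operatorname{ad}(z+u))$ is the projection onto $\mathfrak l$, modulo terms of order $e$ in $u$. So on $\mathfrak l^d$, to order $e$ at $\iota(0)$, the function $f$ is the Gram determinant of the Killing form of $\mathfrak l$.

That form has rank $d-1$ on $\mathfrak t$, so $f\in\mathfrak m^{2d+1}$. But the degree $2d$ part of $\iota^*f$ is a nonzero multiple of $\Delta_d$, a contradiction. Thus $\mathrm{res}_d$ is not injective. Larger $d$ follow by retraction.

Finally, the orbit closure of a commuting tuple contains the tuple of its semisimple parts, so it meets $\mathfrak t^d$. Every element of $\ker\mathrm{res}_d$ therefore vanishes at all points and is nilpotent. The positive statement in types A and C is [Va, CN2]. ∎

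**An independent check for $\mathfrak{so}_7$.** Restrict degree eight invariants from $(\mathfrak{so}_8^4,O_8)$ to $(\mathfrak{so}_7^4,O_7)$. By the first fundamental theorem of invariant theory, this map is surjective, both on all invariants and on those in the commuting ideal.

By the second fundamental theorem, its kernel is spanned by contractions of eight matrices with an $8\times8$ determinant of Kronecker deltas. Each matrix joins two row indices, two column indices, or one of each. The contraction is symmetric within each of these three groups of matrices. By Pieri's rule, the kernel contains only $GL_4$-types with at most three rows.

The determinant $\Delta_4$ has type $(2,2,2,2)$. If it lay in the commuting ideal for $\mathfrak{so}_7$, it would therefore lie in the commuting ideal for $\mathfrak{so}_8$. This is impossible, because it is nonzero on a basis of a Cartan subalgebra of $\mathfrak{so}_8$. So $\Delta_4$ is a nonzero element of $\ker\mathrm{res}_4$ for $\mathfrak{so}_7$.

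We do not decide the Chen–Ngô conjecture for $d=3$ in types B, D, E, F, or for $d=4$ in types D, E.
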